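\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\Sd}{{\mathbb S}^{d-1}}
\newcommand{\vx}{{\mathbf x}}
\newcommand{\vy}{{\mathbf y}}
\newcommand{\mD}{{\mathbf D}}
\newcommand{\cH}{{\mathcal H}}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{On the size and the strength of spherical designs with few angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\Sd$ be an antipodal $s$-distance set with strength $t$. For even $s$ and $s-1\le t\le 2s-5$, Xu, Xu and Yu lowered the Delsarte--Goethals--Seidel bound on $|X|$ by a term of order $d^{t-s+2}$. We lower it by a term of order $d^{(t-1)/2}$, for every $s$ and every $t\le 2s-3$. The new bound is attained in several cases. We then show that for large $s$ almost all of their range is empty: if $d\ge3$, then every $s$-distance set, antipodal or not, has strength $t\le s+O(\sqrt s)$, uniformly in $d$. This replaces the classical inequality $t\le 2s$, and it implies that sharp configurations have bounded strength. Finally, with no assumption on the strength, we lower the Delsarte--Goethals--Seidel bound for antipodal sets by a term of order $d^{\,s-O(\log^4 s)}$.
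\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spherical designs with few angles}
For a finite set $X\subset\Sd$, write $A(X):=\{\langle\vx,\vy\rangle:\vx,\vy\in X,\ \vx\ne\vy\}$. If $|A(X)|=s$, then $X$ is an \emph{$s$-distance set}. It is a \emph{spherical $t$-design} if every polynomial of degree at most $t$ has the same mean over $X$ as over $\Sd$, and the largest such $t$ is its \emph{strength}. It is \emph{antipodal} if $X=-X$, in which case its strength is odd. We study the following question.

\begin{problem}\label{pr}
For which $s$ and $t$ does $\Sd$ contain an antipodal $s$-distance set with strength $t$, and how large can such a set be?
\end{problem}

Put $N_k:=\binom{d+k-1}{k}$ for $k\ge0$, $N_k:=0$ for $k<0$, and $h_k:=N_k-N_{k-2}$. Delsarte, Goethals and Seidel \cite{DGS} proved that $t\le 2s$ for every $X$, and that
\begin{equation}\label{dgs}
|X|\le 2N_{s-1}
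\end{equation}
for antipodal $X$. Equality in (\ref{dgs}) characterizes the tight $(2s-1)$-designs.

\subsection{Related work}
The main theorem of Xu, Xu and Yu \cite[Theorem 1.1]{XXY} states that an antipodal $s$-distance set with strength $t$, where $s$ is even and $s-1\le t\le 2s-5$, satisfies
\begin{equation}\label{xxy}
|X|\le 2N_{s-1}-2h_{t-s+2}.
\end{equation}
For odd $s$ and $s-2\le t\le 2s-5$ the same inequality is due to Nozaki and Suda \cite{NS}. Both proofs show that one Gegenbauer coefficient of the annihilator polynomial avoids a critical value. It is remarked in \cite{NS} that the same information on further coefficients would give a better bound. As far as we know, (\ref{xxy}) has remained the best general estimate.

As for existence, Bannai and Damerell \cite{BD1,BD2} showed that tight designs have bounded strength when $d\ge3$. They first prove that the angles are rational, and then that the relevant Jacobi polynomial cannot have only rational zeros. The first step was extended to $t\ge 2s-2$, $s\ge3$, by Boyvalenkov, Nozaki and Safaei \cite{BNS}, with the icosahedron as the only exception, and to large antipodal sets by Nozaki \cite{Noz}. Sawa and Uchida \cite{SU} studied rational zeros of quasi-orthogonal polynomials in connection with quadrature. The strength is also bounded for designs arising from schemes that are both $P$- and $Q$-polynomial \cite{Suda,LMMST}. We know of no earlier dimension-free bound on $s$ under the sole assumption $t\ge 2s-1$.

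\subsection{Our contributions}

\subsubsection{The general case}
Our first bound puts no parity condition on $s$ and no lower limit on $t$.

\begin{theorem}\label{A}
Let $d\ge2$, and let $X\subset\Sd$ be an antipodal $s$-distance set with strength $t=2e+1\le 2s-3$. Then
\begin{equation}\label{A1}
|X|\le 2N_{s-1}-2\min\{N_e-N_{t-s},\ h_{e+2}\}.
\end{equation}
If $t\le 4d-5$ or $t\ge 2s-7$, then
\begin{equation}\label{A2}
|X|\le 2\,(N_{s-1}-N_e+N_{t-s}).
\end{equation}
\end{theorem}

For $t\le 2s-5$ the minimum in (\ref{A1}) is at least $h_e$, and $e-(t-s+2)=(2s-5-t)/2$. So (\ref{A1}) contains (\ref{xxy}), and it is strictly stronger whenever $d\ge3$ and $t<2s-5$.

\begin{remark}\label{sharp}
The following sets attain (\ref{A2}).
\begin{center}
\begin{tabular}{l|cccc}
$X$ & $d$ & $s$ & $t$ & $|X|$\\ \hline
unit vectors on $16$ equiangular lines & 6&3&3&32\\
roots of $E_7$ &7&4&5&126\\
roots of $E_8$ with a cross-polytope removed &8&4&3&224\\
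dodecahedron &3&5&5&20\\
minimal vectors of the Leech lattice with a cross-polytope removed &24&6&3&196512
\end{tabular}
\end{center}
The third row shows that (\ref{xxy}) cannot be improved for all $s$ on the line $t=2s-5$.
\end{remark}

\subsubsection{The case of large strength}
For large $s$ we settle Problem \ref{pr} in all but a proportion $O(s^{-1/2})$ of the range of (\ref{xxy}): there are no such sets. Antipodality is not needed here.

\begin{theorem}\label{B}
Let $d\ge3$, and let $X\subset\Sd$ be an $s$-distance set with strength $t$. Then
\begin{equation}\label{B1}
t\le s+\max\{4\sqrt{s+1},\ 200\log_3(3s)\}.
\end{equation}
If $\alpha^2\in\Q$ for every $\alpha\in A(X)$, then $t\le s+200\log_3(3s)$.
\end{theorem}

Regular polygons show that $d\ge3$ is necessary. By (\ref{B1}), $t\ge 2s-5$ forces $s<1600$. In particular the sharp configurations of Cohn and Kumar \cite{CK}, for which $t\ge2s-1$, have absolutely bounded strength when $d\ge3$. Closer to the line $t=s$ we gain a full power of $d$ over (\ref{dgs}) and (\ref{xxy}).

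\begin{corollary}\label{cor}
Let $d\ge3$, and let $X\subset\Sd$ be an antipodal $s$-distance set with strength $t>s+200\log_3(3s)$. Then $|X|\le 4N_{s-2}$.
\end{corollary}

\subsubsection{The case of arbitrary strength}
The largest saving in (\ref{xxy}) has order $d^{s-3}$ and requires $t=2s-5$. For large $s$, nearly the same exponent holds without any design hypothesis.

\begin{theorem}\label{C}
There is an absolute constant $C$ such that, for $s\ge2$ and $d\ge 2s$, every antipodal $s$-distance set $X\subset\Sd$ satisfies
\[
|X|\le 2N_{s-1}-2N_{s-\lceil C\log^4 s\rceil}.
\]
\end{theorem}

\begin{remark}
These results do not solve Problem \ref{pr} completely. We do not know whether (\ref{A2}) holds for all $d$ and $t$, nor whether $t-s$ is bounded above for $d\ge3$. The constants in Theorems \ref{B} and \ref{C} are not optimized, and these two theorems say nothing new for small $s$. For $(s,t)=(3,3)$ and $(4,5)$, the special bounds in \cite{XXY} are stronger than (\ref{A2}) when $d$ is large.
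\end{remark}

\subsection{Organization}
Section \ref{s2} fixes notation and collects the tools. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}, which can be read independently.

\section{Preliminaries}\label{s2}

\subsection{Notations}
We write $\int$ for the mean over $\Sd$. Let $S_k$ and $\cH_k$ be the spaces of real homogeneous polynomials and of real homogeneous harmonic polynomials of degree $k$, regarded as functions on $\Sd$. Then $\dim S_k=N_k$, $\dim\cH_k=h_k$ and $S_k=\cH_k\oplus S_{k-2}$. The sequence $h_k$ is nondecreasing, and strictly increasing if $d\ge3$.

Let $G_k\in\Q[x]$ be the Gegenbauer polynomial for the weight $(1-x^2)^{(d-3)/2}$, normalized by $G_k(1)=h_k$. Then $G_k(\langle\vx,\vy\rangle)$ is the reproducing kernel of $\cH_k$. For $d\ge3$ and $j\ge1$, Dougall's linearization formula \cite[Section 6.8]{AAR} gives
\begin{equation}\label{lin}
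G_j^2=\sum_{k=0}^{2j}c_kG_k\quad\text{with } c_2>0 .
\end{equation}

\subsection{Spherical designs}
Put $\mD_k:=(G_k(\langle\vx,\vy\rangle))_{\vx,\vy\in X}$. If $X$ is a $t$-design, then by \cite[Theorem 5.3]{DGS},
\begin{equation}\label{DD}
\mD_i\mD_j=\delta_{ij}|X|\,\mD_j\quad(i+j\le t),\qquad \rank\mD_j=h_j\quad(2j\le t).
\end{equation}
We also use the following result of Nozaki.

\begin{lemma}[{\cite[Theorem 5.4]{Noz}}]\label{noz}
If $X\subset\Sd$ is an antipodal $s$-distance set with $s\ge4$ and $|X|\ge4N_{s-2}+2$, then $A(X)\subset\Q$.
\end{lemma}

\subsection{A bilinear form attached to an antipodal set}\label{form}
Let $X$ be an antipodal $s$-distance set, and let $\hat X$ contain one point from each antipodal pair. Put
\[
m:=s-1,\qquad n:=|\hat X|,\qquad \delta:=N_m-n,\qquad J:=\{0\le j\le m: j\equiv m \ (\mathrm{mod}\ 2)\}.
\]
Since $A(X)\setminus\{-1\}$ is symmetric about $0$, we can write
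\[
F(x):=\prod_{\alpha\in A(X)\setminus\{-1\}}\frac{x-\alpha}{1-\alpha}=\sum_{j\in J}f_jG_j(x),\qquad f_m>0 .
\]
Let $E$ and $E_-$ be the sums of the spaces $\cH_j$, $j\in J$, with $f_j\ne0$ and with $f_j<0$, respectively. For $p,q\in E$ with harmonic components $p_j,q_j$, define
\[
B(p,q):=\sum_{f_j\ne0}\frac1{f_j}\int p_jq_j,\qquad P(p,q):=B(p,q)-\sum_{\vx\in\hat X}p(\vx)q(\vx).
\]
The next lemma refines the dimension count of \cite[Lemma 3.2]{NS}.

\begin{lemma}\label{P}
We have $\delta=\rank P+\sum_{j\in J,\,f_j=0}h_j$. The form $P$ is negative definite on $E_-$ and positive semidefinite on the $P$-orthogonal complement of $E_-$. In particular, $\delta\ge h_j$ whenever $j\in J$ and $f_j\le0$.
\end{lemma}

\begin{proof}
The function $F_\vx:=F(\langle\vx,\cdot\rangle)$ lies in $E$, and $B(F_\vx,q)=q(\vx)$ for $q\in E$. Hence the $F_\vx$, $\vx\in\hat X$, are $B$-orthonormal. Let $U$ be their span and $U^\perp$ its $B$-orthogonal complement. Then $E=U\oplus U^\perp$, the space $U$ lies in the radical of $P$, and $P=B$ is nondegenerate on $U^\perp$. So $\rank P=\dim E-n$, and $P$ has the same negative index as $B$, namely $\dim E_-$. Since $P\le B$, the form $P$ is negative definite on $E_-$, and the lemma follows.
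\end{proof}

\subsection{Three-adic tools}
Let $v$ be the valuation on $\C_3$ with $v(3)=1$, and put $|x|_3:=3^{-v(x)}$. The field $K:=\Q_3(\sqrt{-1},\sqrt3)$ contains a square root of every rational number. Its residue field has $9$ elements, and $v(K^*)=\frac12\Z$.

Let $\DD:=\{x\in\C_3:|x|_3<1\}$. For $\lambda\in\Z_3$ the binomial series $(1+x)^\lambda$ is analytic and has no zeros on $\DD$. Let $f$ be an analytic function on $\DD$ divided by a polynomial. For $u<0$ we denote by $\|f\|_u$ the logarithm to base $3$ of the Gauss norm of $f$ at radius $3^u$, with $\|0\|_u=-\infty$. The following facts are standard \cite[Chapter 6]{Rob}.
\begin{itemize}
\item We have $\|fg\|_u=\|f\|_u+\|g\|_u$, $\|f+g\|_u\le\max\{\|f\|_u,\|g\|_u\}$ and $\|xf'\|_u\le\|f\|_u$.
\item For $f\neq0$, the function $u\mapsto\|f\|_u$ is continuous and piecewise linear. Its right slope at $u$ is the number of zeros minus the number of poles in $|x|_3\le3^u$.
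\item For $f\ne 0$ and irrational $u$, there is a Laurent expansion $f=\sum a_jx^j$ near the radius $3^u$, and $\|f\|_u=\max_j\|a_jx^j\|_u$. A single \emph{dominant term} attains the maximum, and its exponent is the slope at $u$.
\end{itemize}

\section{Proof of Theorem \ref{A}}\label{s3}

We keep the notation of Section \ref{form} and assume that $X$ has strength $t=2e+1\le2s-3$. Note that $e+1\le m$ and that $t-s=2e-m$ has the parity of $m$. We first control all the coefficients $f_j$ with $t-s<j\le e+1$.

\begin{lemma}\label{ties}
Assume that $f_j>0$ for all $j\in J$ with $j\ge e+2$. Then the spaces $\cH_j\subset E$ with $j\le e+1$ are mutually $P$-orthogonal, and $f_j<1/n$ for all $j\in J$ with $t-s<j\le e+1$.
\end{lemma}

\begin{proof}
Two distinct elements of $J$ not exceeding $e+1$ have sum at most $2e$, so the design property gives the first claim.

Suppose that $t-s<j\le e+1$ and $f_j\ge1/n$. As $E_-$ involves only degrees at most $e+1$, the space $\cH_j$ lies in the $P$-orthogonal complement of $E_-$, where $P$ is positive semidefinite. The trace of $P$ in an orthonormal basis of $\cH_j$ is $h_j(1/f_j-n)\le0$. Hence $f_j=1/n$ and $P$ vanishes on $\cH_j$. By the Cauchy--Schwarz inequality on that complement, $\cH_j$ lies in the radical of $P$.

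Put $i:=2e+2-j$. Then $i\in J$, and either $i=j$ or $i\ge e+2$, so $\cH_i\subset E$. Thus $\sum_{\hat X}pq=n\int pq$ for all $p\in\cH_j$ and $q\in\cH_i$. These products together with $S_{2e}$ span $S_jS_i=S_{2e+2}$. So $X$ is a $(t+1)$-design, a contradiction.
\end{proof}

The degree $e+1$ needs one more idea. We borrow the regular element argument from the theory of flat bilinear forms \cite{Moore}.

\begin{lemma}\label{flat}
Let $\Lambda$ be a linear functional on $S_{2e+2}$ with $\Lambda(p^2)>0$ for all nonzero $p\in S_e$. Then the form $\Lambda(pq)$ on $S_{e+1}$ has rank at least $N_e$.
\end{lemma}

\begin{proof}
For $a\in S_1$ define $M_a:S_e\to S_{e+1}^*$ by $(M_ap)(q)=\Lambda(apq)$, and choose $a$ so that $\rank M_a$ is maximal. It suffices to show that $M_a$ is injective. Let $M_ap=0$ and $b\in S_1$. Then $M_bp=M_ap'$ for some $p'\in S_e$, since otherwise $M_{a+\varepsilon b}$ would have larger rank for small $\varepsilon\ne0$. Therefore
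\[
\Lambda(b^2p^2)=\Lambda(ap'\cdot bp)=\Lambda(ap\cdot bp')=0 .
\]
Summing over $b=x_1,\dots,x_d$ gives $\Lambda(p^2)=0$, so $p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $f_j\le0$ for some $j\in J$ with $j\ge e+2$, then $\delta\ge h_{e+2}$ by Lemma \ref{P}. Assume that there is no such $j$. We show that $\delta\ge N_e-N_{t-s}$.

Let $\rho_j$ be the rank of $P$ on $\cH_j$ if $f_j\ne0$, and let $\rho_j:=h_j$ if $f_j=0$. By Lemmas \ref{P} and \ref{ties},
\[
\delta\ge\sum_{j\in J,\ t-s<j\le e+1}\rho_j .
\]
For $j\le e$ and $f_j\ne0$ we have $P(p,q)=(1/f_j-n)\int pq$ on $\cH_j$. So Lemma \ref{ties} gives $\rho_j=h_j$ for each term with $j\le e$. If $e\in J$, these terms add up to $N_e-N_{t-s}$.

If $e+1\in J$, they add up to $N_{e-1}-N_{t-s}$, and we need $\rho_{e+1}\ge N_e-N_{e-1}$. This is clear if $f_{e+1}\le0$, for then $\rho_{e+1}=h_{e+1}$. Otherwise $0<f_{e+1}<1/n$, and we put
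\[
\Lambda(g):=\frac1{f_{e+1}}\int g-\sum_{\vx\in\hat X}g(\vx).
\]
On $S_{2e}$ this is a positive multiple of $\int$. Hence the form $\Lambda(pq)$ is the orthogonal sum of a definite form on $S_{e-1}$ and of $P$ on $\cH_{e+1}$. Lemma \ref{flat} yields $N_{e-1}+\rho_{e+1}\ge N_e$. This proves (\ref{A1}).

If $t\ge2s-7$, the only possible $j\in J$ with $j\ge e+2$ is $m$, and $f_m>0$, so (\ref{A2}) holds. If $t\le4d-5$, then $d\ge\max\{2,(e+3)/2\}$, and so
\[
\frac{N_{e+2}}{N_e}=\frac{(d+e)(d+e+1)}{(e+1)(e+2)}\ge2 .
\]
Thus $h_{e+2}\ge N_e$, and (\ref{A2}) follows from (\ref{A1}).
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s4}

Like that of Bannai and Damerell, our proof consists of a rationality step and an arithmetic step. In our range there need not be an association scheme, and the angles are not the zeros of a known polynomial, so both steps require different arguments.

We begin with rationality. The idea of letting field automorphisms act on the matrices $\mD_j$ is taken from \cite{MW,BNS}.

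\begin{lemma}\label{galois}
Let $d\ge3$, and let $X\subset\Sd$ be an $s$-distance set with strength $t\ge s+4\sqrt{s+1}$. Then $\alpha^2\in\Q$ for all $\alpha\in A(X)$.
\end{lemma}

\begin{proof}
Put $\kappa:=t-s$. Since $t\le2s$, we have $\kappa\le s$ and $2\kappa\le t$. Let $\sigma$ be an automorphism of $\C$, acting entrywise on matrices, and let $0\le i,j\le\kappa$. By interpolation on $A(X)\cup\{1\}$, the matrix $\mD_i^\sigma$ is a linear combination of $\mD_0,\dots,\mD_s$. So $\mD_i^\sigma\mD_j\in\C\mD_j$ by (\ref{DD}). Likewise $\mD_j^{\sigma^{-1}}\mD_i\in\C\mD_i$. Applying $\sigma$ and transposing, we get $\mD_i^\sigma\mD_j\in\C\mD_i^\sigma$. If this product is nonzero, then $\mD_i^\sigma$ and $\mD_j$ are proportional. Comparing their ranks and then their diagonals gives
\begin{equation}\label{orth}
\mD_i^\sigma\mD_j=0\quad\text{unless $i=j$ and $\mD_j^\sigma=\mD_j$.}
\end{equation}

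Suppose that some $\alpha^2$ is irrational, and choose $\sigma$ moving it. Then $\mD_2^\sigma\ne\mD_2$, so $\mD_2^\sigma\mD_k=0$ for all $k\le\kappa$. Let $1\le j\le\kappa/2$ and let $\mathbf M$ be the entrywise square of $\mD_j$. By (\ref{lin}), $\mD_2\mathbf M\ne0$ while $\mD_2^\sigma\mathbf M=0$. Hence $\mathbf M^\sigma\ne\mathbf M$, and so $\mD_j^\sigma\ne\mD_j$. Now (\ref{orth}) shows that $\operatorname{tr}(\mD_i^\sigma\mD_j)=0$ for all $i,j\le\kappa/2$ with $(i,j)\ne(0,0)$.

This means that the functional
\[
\nu(f):=|X|^{-2}\sum_{\vx,\vy\in X}f\bigl(\sigma\langle\vx,\vy\rangle,\langle\vx,\vy\rangle\bigr)
\]
agrees, on polynomials of degree at most $\kappa/2$ in each variable, with integration against the product of two Gegenbauer probability measures. Let $f\ne0$ have degree at most $\kappa/4$ in each variable, and let $\bar f$ have the conjugate coefficients. Then $\nu(f\bar f)>0$, so $f$ does not vanish at all of the $s+1$ points $(\sigma\alpha,\alpha)$, $\alpha\in A(X)\cup\{1\}$. Therefore $s+1\ge(\lfloor\kappa/4\rfloor+1)^2>\kappa^2/16$, a contradiction.
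\end{proof}

The arithmetic step rests on the next lemma, which is in the spirit of the $p$-adic Rolle theorem \cite{Rob}. It says that a locally exact differential whose poles lie in $K$ has almost as many zeros as it has distinct poles. Near a point $\alpha\neq0$, the symbol $x^{\lambda-1}$ stands for the binomial series $(1+(x-\alpha)/\alpha)^{\lambda-1}$. Constant factors play no role.

\begin{lemma}\label{local}
Let $m\ge1$, $L:=\log_3(3m)$ and $\lambda\in\Z_3$. Let $Q$ be a polynomial of degree $n\le m$ whose zeros are simple and lie in $(K\cap\DD)\setminus\{0\}$. Let $W$ be analytic on $\DD$ with $z<\infty$ zeros, counted with multiplicity. Assume that $x^{\lambda-1}WQ^{-2}\,dx$ has residue $0$ at each zero of $Q$. Then
\begin{enumerate}
\item[(i)] $z\ge n-5L$ if $\lambda=1$;
\item[(ii)] $z\ge n-52L$ for every $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R:=W/Q^2$ and $\theta f:=xf'+\lambda f$, so that $\|\theta f\|_u\le\|f\|_u$. Choose $T=\sum_{Q(\alpha)=0}w_\alpha/(x-\alpha)$ so that $R-\theta T$ has no double poles. Since $x^{\lambda-1}\theta T=(x^\lambda T)'$ has no residues, $R-\theta T$ has no simple poles either. Thus
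\[
R=\theta T+A\quad\text{with $A$ analytic on }\DD .
\]
If $T=0$, then $z\ge 2n$, so we assume $T\ne0$.

Let $\phi(u):=\|QR\|_u$. Its slope can decrease only at points of $\frac12\Z$. In particular $\phi$ is convex on $[-\frac12,0)$, and its slope near $0$ is $z-n$. Fix an irrational $u_0\in(-\frac14,0)$. Estimating the mean slope of $\phi$ on $[-\frac12,u_0]$ gives the following criterion.
\begin{itemize}
\item[($*$)] If $\psi\ge\phi$, $\psi(u_0)\le\phi(u_0)+L$, and $\psi$ has mean slope at least $-b$ on $[-\frac12,u_0]$, then $z-n\ge-b-4L$.
\end{itemize}
At $u_0$ the Laurent series of $T$ contains only negative powers. Hence $\|A\|_{u_0}\le\|R\|_{u_0}$, and the dominant term $cx^k$ of $T$ has $-m\le k\le-1$. Put
\[
\psi_0(u):=\max\{\|QT\|_u,\|QA\|_u\}.
\]
Then $\psi_0\ge\phi$, and $\psi_0$ is nondecreasing because $QT$ and $QA$ are analytic. The series of $R$ at $u_0$ contains the term $(\lambda+k)cx^k$. So if $v(\lambda+k)\le L$, then ($*$) applies to $\psi_0$ with $b=0$, and both claims follow.

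From now on assume $v(\lambda+k)>L$. Then
\begin{equation}\label{nonres}
v(\lambda+j)=v(j-k)\le L\qquad(-2m\le j<0,\ j\ne k).
\end{equation}
Put $T_1:=T-cx^k$, so that $R=\theta T_1+(\lambda+k)cx^k+A$, and let
\[
\psi_1(u):=\max\{\|QT_1\|_u,\ \|(\lambda+k)cx^kQ\|_u,\ \|QA\|_u\}.
\]
Then $\psi_1\ge\phi$, and $\psi_1$ is convex with all slopes at least $k$. The function $T_1$ has at most $2m$ poles, so its dominant exponent $j$ is always at least $-2m$. If $j<0$ and $j\ne k$, the coefficient of $x^j$ in $R$ is $\lambda+j$ times that in $T_1$. By (\ref{nonres}),
\begin{equation}\label{T1}
\|T_1\|_u\le\|R\|_u+L\quad\text{whenever the dominant exponent of $T_1$ is negative and $\ne k$.}
\end{equation}
This applies at $u_0$, so $\psi_1(u_0)\le\phi(u_0)+L$.

(i) If $\lambda=1$, then $v(1+k)>L$ forces $k=-1$. So ($*$) applies to $\psi_1$ with $b=1\le L$.

(ii) We first note that the slope of $\phi$ drops by at most $40L$ at any point. Indeed, the zeros of $Q$ on a circle $|x|_3=3^u$ lie in at most $8$ disjoint discs $|x-a|_3<|a|_3$, and we may take $a\in K$ with $Q(a)\ne0$. In the coordinate $y=x/a-1$, the factor $x^{\lambda-1}$ and the factors of $Q$ with zeros elsewhere are analytic units. So by (i), the number of zeros of $Q$ in each disc exceeds that of $W$ by at most $5L$.

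The difference $\|T_1\|_u-\|cx^k\|_u$ is negative at $u_0$. It vanishes for $u\ll0$, since $T$ is regular at $0$. Let $u_*$ be its largest zero below $u_0$. Just to the right of $u_*$ the dominant exponent of $T_1$ is less than $k$. By (\ref{T1}) and continuity,
\[
\|cx^k\|_{u_*}=\|T_1\|_{u_*}\le\|R\|_{u_*}+L .
\]
The same upper bound follows for $T=T_1+cx^k$ and for $A=R-\theta T$. Hence
\begin{equation}\label{both}
\psi_0(u_*)\le\phi(u_*)+L\quad\text{and}\quad\psi_1(u_*)\le\phi(u_*)+L .
\end{equation}
The first inequality gives $\phi(u_*-\frac14)\le\psi_0(u_*)\le\phi(u_*)+L$, so $\phi$ has slope at least $-4L$ somewhere in $(u_*-\frac14,u_*)$. The interval $(u_*-\frac14,u_*+\frac14)$ contains at most one point of $\frac12\Z$. Thus $\phi$ has slope at least $-44L$ on $(u_*,u_*+\frac14)\cap(-\infty,0)$.

If $u_*\ge-\frac12$, convexity gives $z-n\ge-44L$. If $u_*<-\frac12$, the second inequality in (\ref{both}) gives
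\[
\psi_1(u_*+\tfrac14)\ge\phi(u_*+\tfrac14)\ge\phi(u_*)-11L\ge\psi_1(u_*)-12L .
\]
So the convex function $\psi_1$ has mean slope at least $-48L$ on $[u_*,u_*+\frac14]$, and therefore also on $[-\frac12,u_0]$. Now ($*$) with $b=48L$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{galois} it suffices to prove the second statement, and we may assume $t\ge3$. Let $\alpha_1,\dots,\alpha_m$ be the elements of $A(X)\setminus\{-1\}$, so that $1\le m\le s$. Let $w_i$ be $1-\alpha_i^2$ times the number of ordered pairs in $X$ with inner product $\alpha_i$.

For a polynomial $h$ of degree at most $t-3$, put $g:=(1-x^2)h'-(d+1)xh$. Then $(1-x^2)g$ has degree at most $t$, and its product with the weight $(1-x^2)^{(d-3)/2}$ is the derivative of $(1-x^2)^{(d+1)/2}h$. The design property therefore gives
\begin{equation}\label{quad}
\sum_{i=1}^m w_i\,g(\alpha_i)=0 .
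\end{equation}
Put $Q:=\prod_i(x-\alpha_i)$ and $T:=\sum_iw_i/(x-\alpha_i)$, and define a polynomial $\Omega$ by
\[
\frac{\Omega}{Q^2}=(1-x^2)T'+(d-1)xT-d\sum_iw_i .
\]
The right side has double poles, so $\Omega\ne0$, and it vanishes at infinity. The residue of $h\Omega/Q^2$ at $\alpha_i$ is $-w_ig(\alpha_i)$. Taking $h=1,x,\dots,x^{t-3}$ in (\ref{quad}) shows that $\Omega/Q^2=O(x^{1-t})$ at infinity. Thus
\begin{equation}\label{degup}
\deg\Omega\le2m-t+1 .
\end{equation}

Since all $\alpha_i^2$ are rational, we can embed $\Q(\alpha_1,\dots,\alpha_m)$ in $K$. Near each $\alpha_i$ the differential
\[
(1-x^2)^{-(d+1)/2}\,\Omega\, Q^{-2}\,dx
\]
differs from the differential of $(1-x^2)^{-(d-1)/2}T$ by a regular one, so its residue there is $0$.

The field $K$ is covered by ten disjoint discs: nine of the form $|x-a|_3<1$, and $|x|_3>1$. The points $1,-1,\infty$ lie in three different ones, on which we use the coordinates $y=x-1$, $x+1$ and $1/x$. On each of the other seven we use $y=x-a$ with $a\in K$ and $Q(a)\ne0$. As $(d+1)/2\in\Z_3$, on each disc the differential has the shape required in Lemma \ref{local}, with $\lambda=1$ on the last seven. Here $W$ has as many zeros as $\Omega$ has in the disc, the power of $y$ at $\infty$ being absorbed in $\lambda$. Summing over the discs, we get
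\[
\deg\Omega\ge m-(3\cdot52+7\cdot5)\log_3(3m).
\]
Together with (\ref{degup}) this gives $t\le m+1+191\log_3(3m)\le s+200\log_3(3s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{B} some angle is irrational, and $t\le2s$ forces $s\ge4$. Since $|X|$ is even, Lemma \ref{noz} gives the bound.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s5}

We return to the notation of Section \ref{form}. We show that if $\delta$ is small, then the leading coefficients of $F$ are those of a Gegenbauer polynomial, and that a polynomial with rational zeros cannot share many of them. The first step is a commutator argument, similar to the one behind M\"oller's lower bound for cubature formulas \cite{Mol}.

\begin{lemma}\label{jump}
If $j,j+2\in J$ and $f_j\ne f_{j+2}$, then $\delta\ge\binom{d+j-2}{j}$.
\end{lemma}

\begin{proof}
Since $\binom{d+j-2}{j}\le h_j\le h_{j+2}$, Lemma \ref{P} allows us to assume $f_jf_{j+2}\ne0$. For $q\in\cH_{j+1}$, the function $x_aq$ lies in $\cH_{j+2}\oplus\cH_j$, and its second component is $\partial_aq/(d+2j)$. Hence for $p,q\in\cH_{j+1}$,
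\[
P(x_1p,x_2q)-P(x_2p,x_1q)=\frac{f_j^{-1}-f_{j+2}^{-1}}{d+2j}\int p\,(x_1\partial_2-x_2\partial_1)q .
\]
The left side is a form of rank at most $2\delta$. Put $\zeta:=x_1+\sqrt{-1}\,x_2$. The complexification of $\cH_{j+1}\cong S_{j+1}/S_{j-1}$ has a basis consisting of the monomials in $\zeta,\bar\zeta,x_3,\dots,x_d$ that are not divisible by $\zeta\bar\zeta$. These are eigenvectors of $x_1\partial_2-x_2\partial_1$, and the eigenvalue is nonzero exactly when $\zeta$ or $\bar\zeta$ occurs. So the right side has rank $2\binom{d+j-2}{j}$.
\end{proof}

In the rest of this section, $\ell$ is the least integer with $3^\ell>2m$, and all implied constants are absolute. The next lemma uses a device known from Arkhipov's work on the Hilbert--Kamke problem \cite{Ark}.

\begin{lemma}\label{power}
Let $z_1,\dots,z_m\in\Q_3$ be not all zero. Then there is an integer $a\in[2\ell,4\ell]$ with $v(\sum_iz_i^a)<a\min_iv(z_i)+\ell$.
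\end{lemma}

\begin{proof}
We may assume $\min_iv(z_i)=0$. Modulo $3^\ell$, the polynomial
\[
\chi(z):=z^{2\ell}\sum_{j<\ell}\binom{\ell+j-1}{j}(1-z^2)^j
\]
equals $1$ on the units of $\Z_3$ and $0$ on $3\Z_3$. So $\sum_i\chi(z_i)\not\equiv0\pmod{3^\ell}$, and one of the monomials of $\chi$ gives the claim.
\end{proof}

Let $\Theta=\sum_i\epsilon_ix^{m-i}$ be the monic multiple of the ultraspherical polynomial $C_m^{(d/2)}=\sum_{j\in J}G_j$. Put $p_j:=d+2m-2j$ and $q_j:=d+m+1-j$. By \cite[Section 4.7]{Sze}, $\epsilon_i=0$ for odd $i$, and
\begin{equation}\label{eps}
\epsilon_{2i}=(-1)^i\,\frac{m(m-1)\cdots(m-2i+1)}{2^i\,i!\,p_1\cdots p_i}.
\end{equation}
If $Y_k$ is the monic multiple of $C_k^{(d/2+1)}$, the formulas in the same section give $\Theta'=mY_{m-1}$, $\Theta=xY_{m-1}-b_1Y_{m-2}$ and $Y_{m-j+1}=xY_{m-j}-b_jY_{m-j-1}$, where
\begin{equation}\label{bj}
b_1=\frac{m-1}{p_1},\qquad b_j=\frac{(m-j)\,q_j}{p_{j-1}p_j}\quad(2\le j<m).
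\end{equation}
These relations are the continued fraction expansion of $\Theta'/\Theta$. Consequently the functional $\Lambda_0(g):=\sum_{\Theta(\beta)=0}g(\beta)$ has monic orthogonal polynomials $\pi_j$ satisfying
\begin{equation}\label{pi}
\pi_0=1,\quad\pi_1=x,\quad\pi_{j+1}=x\pi_j-b_j\pi_{j-1},\qquad\gamma_j:=\Lambda_0(\pi_j^2)=mb_1\cdots b_j .
\end{equation}

\begin{prop}\label{top}
Let $d,m\ge2$, $0\le M\le m$ and $\alpha_1,\dots,\alpha_m\in\Q_3$. If $\prod_i(x-\alpha_i)-\Theta$ has degree less than $m-M$, then $M=O(\ell^4)$.
\end{prop}

\begin{proof}
Replacing $M$ by $\lfloor M/4\rfloor$, we may assume $M\le m/4$. For $g\in\Q_3[x]$ put
\[
\Lambda(g):=\sum_ig(\alpha_i),\qquad w(g):=\min_iv(g(\alpha_i)).
\]
By Newton's identities, $\Lambda=\Lambda_0$ in degrees up to $M$. Let $u\ge1$ be an integer with $20\ell u\le M$. For any monic polynomials $g_i,\tilde g_i$ of degree $i$,
\begin{equation}\label{Delta}
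\Delta:=\det\bigl(\Lambda(g_i\tilde g_k)\bigr)_{0\le i,k<u}=\gamma_0\gamma_1\cdots\gamma_{u-1}.
\end{equation}
We bound $u$ by comparing the valuations of the two sides.

\smallskip
\emph{Step 1: valuations of the coefficients.} The numbers $p_j$ $(1\le j\le M)$ and $q_j$ $(2\le j\le M)$ are distinct integers between $d$ and $d+2m$. So at most one of them is divisible by $3^\ell$. If there is one, we call it \emph{exceptional}, and denote its index by $j_0$ and its valuation by $\omega$.

Among $i$ consecutive terms of a progression with difference $1$ or $2$, the number of multiples of $3^k$ is $i/3^k+O(1)$. So each product of $i$ consecutive factors in (\ref{eps}) or in $\gamma_j$ has valuation $i/2+O(\ell)$, plus $\omega$ if it contains the exceptional number. Hence, for $i\le M$ and up to errors $O(\ell)$, we have $v(\epsilon_{2i})=0$ and $v(\gamma_i)=0$, with the following exceptions.
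\begin{itemize}
\item If $p_{j_0}$ is exceptional, then $v(\epsilon_{2i})=-\omega$ for $i\ge j_0$, $v(\gamma_{j_0})=-\omega$, and $v(\gamma_i)=-2\omega$ for $i>j_0$.
\item If $q_{j_0}$ is exceptional, then $v(\gamma_i)=\omega$ for $i\ge j_0$.
\end{itemize}

\emph{Step 2: polynomials that are small at every $\alpha_i$.} Put
\[
\tilde\Theta:=\sum_{i\le20\ell u}\epsilon_ix^{m-i},\qquad V:=-\min_{i\le20\ell u}v(\epsilon_i)\ge0 .
\]
The zeros $\beta\in\C_3$ of $\tilde\Theta$ have the same power sums as the $\alpha_i$ up to degree $20\ell u$. So Lemma \ref{power}, applied to the numbers $g(\alpha_i)$, gives
\begin{equation}\label{transfer}
w(g)\ge\min_\beta v(g(\beta))-\tfrac12\qquad(g\in\Q_3[x],\ \deg g\le5u).
\end{equation}
By the Newton polygon, the negative values among the $v(\beta)$ add up to $-V$. Let $R\in\Q_3[x]$ be the monic factor of $\tilde\Theta$ formed by the zeros with $v(\beta)<-\frac14$. Its degree $r$ is at most $4V$, its coefficients have valuation at least $-V$, and $v(R(\beta))\ge-V$ for all $\beta$. Write $(x)_k:=x(x-1)\cdots(x-k+1)$. We claim that, if $r\le u$,
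\begin{equation}\label{small}
w\bigl(R\cdot(x)_k\cdot x^j\bigr)\ge k/2-V-\ell\qquad(0\le j,k\le u).
\end{equation}
At a point $\alpha_i\in\Z_3$ this follows from $v(k!)\ge k/2-\ell$. Let $v(\alpha_i)\le-1$ and $h:=j+k$. Then $v((\alpha_i)_k)=kv(\alpha_i)$, and (\ref{transfer}) gives
\[
v(R(\alpha_i)\alpha_i^h)\ge w(Rx^{2h})+h\ge h/2-V-\tfrac12 .
\]
This proves (\ref{small}).

Next, the monic polynomial $\tau_i:=\sum_{j\le i}\epsilon_jx^{i-j}$, $i<u$, satisfies $v(\tau_i(\beta))\ge-V$ for all $\beta$. This is clear if $v(\beta)\ge0$, and otherwise it follows from $\tau_i(\beta)=-\sum_{i<j\le20\ell u}\epsilon_j\beta^{i-j}$. Put $g_i:=\tau_i$ for $i<r$ and $g_i:=R\cdot(x)_{i-r}$ for $i\ge r$. By (\ref{transfer}) and (\ref{small}),
\begin{equation}\label{gi}
w(g_i)\ge(i-r)/2-V-\ell\qquad(0\le i<u).
\end{equation}

\emph{Step 3: three bounds on $u$.}

(a) \emph{If no $p_j$ with $j\le10\ell u$ and no $q_j$ with $j<u$ is exceptional, then $u=O(\ell)$.} Here $V,r=O(\ell)$. By (\ref{gi}), $v(\Delta)\ge2\sum_iw(g_i)\ge u^2/2-O(\ell u)$, while Step 1 gives $v(\Delta)=O(\ell u)$.

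(b) \emph{If $p_{j_0}$ is exceptional, then $u=O(\ell j_0)$.} We may assume $u\ge2j_0$, so that $V=\omega+O(\ell)$. The $2j_0$ smallest values $v(\beta)$ have sum at most $v(\epsilon_{2j_0})=-V+O(\ell)$, whence $r\le2j_0+O(\ell)$. Moreover $\min_\beta v(\beta)=\min_{1\le i\le 20\ell u}v(\epsilon_i)/i$, so (\ref{transfer}) gives $w(x)\ge-\omega/(2j_0)-O(\ell)$. For both the rows and the columns of (\ref{Delta}), use $x^i$ when $i<2j_0$ and $g_i$ when $i\ge2j_0$. We obtain
\[
v(\Delta)\ge u^2/2-(2j_0-1)\omega-2(u-2j_0)\omega-O(\ell j_0u).
\]
Step 1 gives $v(\Delta)=-(2u-2j_0-1)\omega+O(\ell u)$. The terms in $\omega$ cancel, and the claim follows.

(c) \emph{If $q_{j_0}$ is exceptional, then $u=O(\ell^2j_0)$.} Here $V,r=O(\ell)$, and we may assume $u>\max\{j_0,r\}$. Put $\pi:=\pi_{j_0}$. By (\ref{pi}), the coefficients of $\pi^{a-1}x^k$ in the basis $(\pi_i)$ are integer polynomials in the $b_j$ of degree at most $(aj_0+k)/2$. Also $v(b_j)>-2\ell$ for $j\le M$, by (\ref{bj}). Hence, in degrees up to $M$ and for $a\ge1$,
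\begin{equation}\label{mom}
v(\Lambda(x^k))\ge-\ell k,\qquad v(\Lambda(\pi^ax^k))\ge v(\gamma_{j_0})-\ell(aj_0+k).
\end{equation}
The numbers $\pi(\alpha_i)$ are not all zero, because $\gamma_{j_0}\ne0$. Lemma \ref{power} and (\ref{mom}) provide $a\in[2\ell,4\ell]$ with $w(\pi^a)\ge\omega-O(\ell^2j_0)$. Put $r':=aj_0+r=O(\ell j_0)$. In (\ref{Delta}) take the columns $x^k$ and the following rows. The bounds come from (\ref{mom}) and (\ref{small}).
\[
\begin{array}{l|l|l}
\text{range}&\text{row polynomial}&\text{valuation of each entry}\\ \hline
i<j_0&x^i&\ge-O(\ell u)\\
j_0\le i<r'&\pi x^{i-j_0}&\ge\omega-O(\ell u)\\
i\ge r'&\pi^aR\cdot(x)_{i-r'}&\ge\omega+(i-r')/2-O(\ell^2j_0)
\end{array}
\]
Therefore $v(\Delta)\ge(u-j_0)\omega+u^2/4-O(\ell^2j_0u)$. Step 1 gives $v(\Delta)=(u-j_0)\omega+O(\ell u)$, and the claim follows.

\smallskip
\emph{Step 4: conclusion.} Choose an absolute integer $C_1$ so large that $u=C_1\ell$ violates the conclusion of (a). If $M\ge20C_1\ell^2$, then either some $p_{j_0}$ with $j_0=O(\ell^2)$ or some $q_{j_0}$ with $j_0=O(\ell)$ is exceptional. Now (b) or (c), applied with $u=\lfloor M/(20\ell)\rfloor$, gives $u=O(\ell^3)$. Hence $M=O(\ell^4)$.
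\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By (\ref{dgs}) and by taking $C$ large, we may assume $s\ge4$. Suppose that $\delta<N_k$ for some $0\le k\le m-1$. It suffices to show that $s-k=O(\log^4s)$. Since $d\ge2s$,
\[
n>N_m-N_{m-1}=\frac{d-1}{m}N_{m-1}>2N_{m-1}.
\]
So the zeros of $F$ are rational by Lemma \ref{noz}. For $k<j\le m$ we have $\binom{d+j-2}{j}=\frac{d-1}{j}N_{j-1}\ge N_k$. By Lemma \ref{jump}, $f_j=f_m$ for all $j\in J$ with $j>k$. Thus the monic multiple of $F$ differs from $\Theta$ by a polynomial of degree at most $k$. Proposition \ref{top} with $M=m-k-1$ completes the proof.
\end{proof}

\end{document}
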